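# Relaxation to equilibrium and Fick's law for hard-sphere gases in one space dimension, for data of arbitrary size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the nonlinear hard-sphere Boltzmann equation in one space dimension, for a single gas or a mixture with arbitrary molecular masses. We assume no smallness, no truncation of the kernel and no a priori bound. On the circle, every solution with bounded data decaying rapidly in velocity converges exponentially fast to equilibrium. On the line, we treat the diffusion problem of Sotirov and Yu for data of any size: a finite amount of gas A is released into an arbitrary localized perturbation of a Maxwellian gas B. The mixture returns uniformly to equilibrium, and A converges in $L^1$ to the Gaussian predicted by Fick's law.

## 1. Introduction

### 1.1 Results

Consider finitely many species with masses $m_i>0$ and cross-sections $\sigma_{ij}=\sigma_{ji}>0$. A state is $z=(i,v)$ with $v\in\mathbb R^3$, and $\int dz$ sums over $i$ and integrates over $v$. States $z=(i,v)$ and $z_*=(j,w)$ collide into $z'=(i,v')$ and $z_*'=(j,w')$, where
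$$v'=av+bw+b|v-w|\omega,\qquad w'=av+bw-a|v-w|\omega,\qquad a=\frac{m_i}{m_i+m_j},\quad b=1-a .$$
Let $d\omega$ be the uniform probability on $S^2$, $\mathsf B=\sigma_{ij}|v-w|$ and $\mathsf T=\partial_t+v_1\partial_x$. The Boltzmann system for $f(t,x,z)\ge0$ is
$$\mathsf Tf=Q(f)=\iint \mathsf B\,(f'f_*'-ff_*)\,dz_*d\omega=Q^+(f)-\nu[f]f,\qquad \nu[f]=\int\mathsf Bf_*\,dz_* .\tag{1.1}$$
Here $x\in\mathbb T=\mathbb R/\mathbb Z$ or $x\in\mathbb R$. Put
$$\langle z\rangle=(1+m_i|v|^2)^{1/2},\qquad \|f\|_k=\operatorname{ess\,sup}\,\langle z\rangle^k|f|,\qquad \mu(z)=\mu_i(v)=(m_i/2\pi)^{3/2}e^{-m_i|v|^2/2}.$$
For numbers and vectors, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. A *solution* is a nonnegative $f$ that satisfies (1.1) along almost every characteristic, with every $\|f(t)\|_k$ locally bounded in $t$.

**Theorem A (circle).** *Let $f^{in}\ge0$ satisfy $\|f^{in}\|_k<\infty$ for all $k$, each species having positive mass. Let $\mathcal M$ be the Maxwellian equilibrium with the same species masses, total momentum and total energy. Then (1.1) has a unique global solution on $\mathbb T$, and for every $k$*
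$$\|f(t)-\mathcal M\|_k\le C_ke^{-\lambda t}.$$
*The rate $\lambda>0$ depends only on $\mathcal M$, $m_i$ and $\sigma_{ij}$.*

Vacuum and discontinuities are allowed. By reflection, the theorem covers a tube with specularly reflecting ends, for example two gases initially separated by a diaphragm.

On the line, take two species $A,B$ and the background $\bar f=(0,\mu_B)$. Define
$$\mathcal L\psi(v)=\sigma_{AB}\iint|v-w|\,\mu_B(w)\,(\psi(v')-\psi(v))\,dw\,d\omega ,$$
where $v$ is the velocity of an $A$ molecule. Let $\psi$ solve $-\mathcal L\psi=v_1$ (see §6.1), and set
$$\kappa=\int v_1\psi\,\mu_A\,dv>0,\qquad \Gamma_t(x)=(4\pi\kappa t)^{-1/2}e^{-x^2/4\kappa t},$$
$$H(t)=\iint\Big(f_A\log\frac{f_A}{\mu_A}+f_B\log\frac{f_B}{\mu_B}-f_B+\mu_B\Big)\,dv\,dx .$$
The number $\kappa$ is the cross-species diffusion coefficient of [SY].

**Theorem B (line).** *Let $f^{in}\ge0$ satisfy $\|\langle x\rangle^3(f^{in}-\bar f)\|_k<\infty$ for all $k$, and let $N=\iint f_A^{in}\ge 0$. Then (1.1) has a unique global solution on $\mathbb R$, and:*

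1. *$\|f(t)-\bar f\|_k\to0$ as $t\to\infty$, for every $k$;*
2. *(Fick's law) $\|f_A(t)-N\,\Gamma_t\,\mu_A\|_{L^1_{x,v}}\le Ct^{-1/40}$ for $t\ge1$;*
3. *$H(t)+\frac N2\log t$ has a finite limit.*

For $N=0$, this is the global asymptotic stability of the Maxwellian of a single gas on the line.

### 1.2 Earlier work and what is new

*Small data.* Sotirov and Yu [SY], building on [LY], obtained pointwise estimates for the linearization of the problem in Theorem B. They report a nonlinear extension for small data when $m_A>m_B$. See [Wu] for the periodic problem. Exponential stability near equilibrium on the torus, with polynomial weights, is due to [GMM] for one gas and to [BrD] for mixtures. Large amplitudes are allowed in [DHWY], under smallness conditions in integral norms.

*Conditional results.* Renormalized solutions approach Maxwellians along subsequences, with no rate [Li]. Desvillettes and Villani [DV] proved almost exponential convergence for large solutions, assuming uniform-in-time smoothness and decay. He, Jiang, Kim, Lee and Park [HJKLP] obtain exponential convergence, assuming a uniform-in-time bound on the velocity tails.

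*Large data in one dimension.* Interaction functionals go back to Tartar [Ta], Bony [Bo] and Cercignani [Ce]. Global strong solutions for truncated kernels were constructed in [BCP, Wy]. The best previous result is that of Zhu [Zh]. For a single hard-sphere gas with finite relative entropy, he proves global well-posedness with the bound $\|f(t)\|_k\le\|f^{in}\|_k\,e^{C(1+t)}$, $k>6$.

To our knowledge, the following are new:

- uniform-in-time pointwise bounds and unconditional uniform convergence to equilibrium, already for a single gas;
- large-data global well-posedness for mixtures with unequal masses;
- Fick's law for the nonlinear system without smallness.

We do not expect the exponent $1/40$ to be optimal. The constants $C_k$ in Theorem A come from a compactness argument, and we obtain no rate in Theorem B(1).

### 1.3 Method

Two ingredients have counterparts in [Zh]. Entropy dissipation recovers the full relative speed from the one-dimensional interaction estimate. The loss term absorbs the gain term up to a flux weighted by $|v_1-w_1|$.

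For uniform bounds we prove an $L^4$ inequality in which this flux involves only a part of $f$ of small mass. We cancel it with an interaction weight, in the spirit of the Glimm-type functionals of [HT]. A second weight supplies damping along characteristics, even across vacuum.

On the line, mixing releases an infinite amount of free energy, so the H-theorem gives only bounds of size $\log t$. We prove Fick's law from these weak bounds, working with $\sqrt f$ as in the theory of fluid limits [BGL]. Fick's law then shows that diffusion dissipates all but a bounded part of this free energy, and the uniform bounds apply.

Throughout, pointwise statements hold almost everywhere, and constants may depend on $m_i$, $\sigma_{ij}$ and $f^{in}$.

## 2. The gain term and local theory

The measure $dz\,dz_*d\omega$ and the kernel $\mathsf B$ are invariant under exchanging the two particles and under reversing the collision.

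Let $\hat z=(\hat\imath,\hat v)$ denote either outgoing state. Then $\hat v-w=a(v-w)+a'|v-w|\omega$, with $a'=b$ or $a'=-a$. Since $\omega_1$ is uniform on $[-1,1]$, every interval $I$ satisfies
$$\int 1_{\hat v_1\in I}\,d\omega\le C|I|/|v-w| .\tag{2.1}$$

Put $\gamma=|\hat v-w|/|v-w|$ and $\theta=\omega\cdot(v-w)/|v-w|$. Then $\gamma^2=a^2+a'^2+2aa'\theta$. So $\gamma\le\gamma_0:=(m_i/m_{\hat\imath})^{1/2}$, and the law of $\gamma$ has density at most $C\gamma$. Fix $w$ and $\theta$, and let the azimuth of $\omega$ be uniform. By rotation invariance, the image of $dv$ under $v\mapsto\hat v$ is $\gamma^{-3}d\hat v$. Hence, for $\Phi\ge0$,
$$\iint\mathsf B\,\Phi(\gamma,\hat v)\,dv\,d\omega\le C\int\!\!\int_0^{\gamma_0}\Phi(\gamma,\hat v)\,\gamma^{-3}d\gamma\;|\hat v-w|\,d\hat v .\tag{2.2}$$

Let $G(\phi,\chi)=\iint\mathsf B(\phi'\chi_*'+\chi'\phi_*')\,dz_*d\omega$. This form is symmetric, $Q^+(f)=\frac12G(f,f)$, and
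$$\int G(\phi,\chi)\zeta\,dz=\sum_{\hat z}\int\mathsf B\,\phi\,\chi_*\,\zeta(\hat z)\,dz\,dz_*d\omega .$$

**Lemma 2.1.** *Let $\phi,\chi\ge0$ be functions of $z$.*

*(a) For $k\ge0$, $\ \langle z\rangle^kG(\phi,\chi)\le C_k\|\langle z\rangle^{k+1}\phi\|_{L^2}\|\langle z\rangle^{k+1}\chi\|_{L^2}$.*

*(b) If $\|\chi\|_3\le K$ and $\langle z\rangle\le R$, then $G(\phi,\chi)(z)\le C_{K,R}\int(|v-w|+|v-w|^{-1})\phi_*\,dz_*$.*

*(c) There is $C_0$ such that, for $k\ge4$ and any sufficiently large $R_k$, the operator $G^<(\phi,\chi)(z):=G(\phi,\chi1_{\langle\cdot\rangle\le\langle z\rangle/R_k})(z)$ satisfies*
$$G^<(\langle\cdot\rangle^{-k},\chi)\le\frac{C_0}k\langle z\rangle^{-k}\nu[\chi],\qquad \int\phi^3\langle z\rangle^kG^<(\langle\cdot\rangle^{-k}\phi,\chi)\,dz\le\frac{C_0}k\int\nu[\chi]\phi^4dz .$$

*Proof.* (a) Both $\langle z\rangle$ and $\mathsf B$ are at most $C\langle z'\rangle\langle z_*'\rangle$. So it suffices to bound $\iint\phi'\chi_*'\,dw\,d\omega$ by $C\|\phi\|_{L^2}\|\chi\|_{L^2}$. Fix $v$ and $\theta$. The images of $dw$ under $w\mapsto v'$ and $w\mapsto w'$ have densities $\gamma_1^{-3}$ and $\gamma_2^{-3}$, where $\gamma_1^2=2b^2(1-\theta)$ and $\gamma_2^2\ge2ab(1+\theta)$. Apply Cauchy–Schwarz and integrate $(1-\theta^2)^{-3/4}$.

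(b) In the weak form, let $\chi$ be evaluated at $z$ and $\phi$ at $z_*$. If $\langle\hat z\rangle\le R$, then $|v-w|\le C\langle v\rangle(|\hat v-w|+R)$. Hence $\chi(z)\le C\min(1,\gamma/\bar\gamma)^3$, with $\bar\gamma=|\hat v-w|/(|\hat v-w|+R)$. Now (2.2) gives a kernel bounded by $C|\hat v-w|\bar\gamma^{-2}$.

(c) Suppose $\langle\hat z\rangle\ge R_k\langle z_*\rangle$. Conservation of energy gives $\langle z\rangle\ge\frac12R_k\langle z_*\rangle$. So $\langle\hat z\rangle$ and $\langle z\rangle$ equal $\sqrt{m_{\hat\imath}}|\hat v-w|$ and $\sqrt{m_i}|v-w|$ up to factors $1+O(1/R_k)$. For large $R_k$,
$$\langle\hat z\rangle^k\le2(\gamma/\gamma_0)^k\langle z\rangle^k .$$
Both $\int_0^{\gamma_0}(\gamma/\gamma_0)^k\gamma^{-3}d\gamma$ and $\int(\gamma/\gamma_0)^kd\omega$ are at most $C/k$. The first claim follows from (2.2). For the second, use also $\phi(z)\phi(\hat z)^3\le\phi(z)^4+\phi(\hat z)^4$. ∎

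Fix $k_0=\max(5,12C_0)$.

**Lemma 2.2.** *Nonnegative data with all $\|f^{in}\|_k$ finite have a solution on an interval whose length depends only on $\|f^{in}\|_{k_0}$. Solutions are unique. In the setting of Theorem B, every $\|\langle x\rangle^3(f-\bar f)\|_k$ is locally bounded in time.*

*Proof.* Let $k\ge k_0$. For fixed $z$, split $f=f^<+f^>$ at $\langle\cdot\rangle=\langle z\rangle/R_k$. Then $Q^+(f)\le G(f,f^<)+\frac12G(f^>,f^>)$. Also $\|\langle\cdot\rangle f^>\|_{L^2}\le C\|f\|_n\langle z\rangle^{5/2-n}$ for $n\ge3$. Lemma 2.1(c), together with (a) without weight, gives at each $x$
$$\langle z\rangle^kQ^+(f)\le\|f\|_k\big(\tfrac1{12}\nu[f]+C_k\|f\|_5\big),\qquad \langle z\rangle^k|G(\phi,f)|\le\|\phi\|_k\big(\tfrac1{12}\nu[f]+C_k\|f\|_{k+3}\big).\tag{2.3}$$

If $\nu\ge0$, $X$ is nondecreasing and $|\mathsf T\phi+\nu\phi|\le(\frac14\nu+C)X(t)$, then Duhamel's formula gives
$$\|\phi(t)\|_0\le\|\phi(0)\|_0+\tfrac14X(t)+C\int_0^tX.\tag{2.4}$$

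Iterate $\mathsf Tf^{n+1}+\nu[f^n]f^{n+1}=Q^+(f^n)$ from $f^0=0$. By (2.3), (2.4) and induction, $\|f^n\|_{k_0}\le2\|f^{in}\|_{k_0}$ on a short interval. On the same interval $\|f^n(t)\|_k\le2\|f^{in}\|_ke^{C_kt}$ for every $k\ge k_0$. With $\delta^n=f^n-f^{n-1}$ and $\Sigma^n=\frac12(f^n+f^{n-1})$,
$$\mathsf T\delta^{n+1}+\nu[\Sigma^n]\delta^{n+1}=G(\delta^n,\Sigma^n)-\nu[\delta^n]\Sigma^{n+1}.$$
So the iteration contracts in the norm $\sup_te^{-C't}\|\cdot\|_{k_0}$ for large $C'$.

The difference $\delta$ of two solutions obeys the same equation, which gives uniqueness. For the decay in $x$, take $\delta=f-\bar f$ and apply (2.3) and (2.4) to $\varpi\delta$, where $\varpi=\min(\langle x\rangle,L)^3\langle z\rangle^k+\langle z\rangle^{k+3}$. Since $|\mathsf T\varpi|\le C\varpi$ uniformly in $L$, we may let $L\to\infty$. ∎

## 3. Entropy and interaction estimates

In this section $f$ is a solution with data as in Theorem A or B, and $\nu=\nu[f]$. **On the circle we put $\bar f=0$** and $H=\iint f\log(f/\mu)$. Define
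$$h=\frac{(f-\bar f)^2}{f+\bar f},\qquad\beta=\frac{|f-\bar f|}{f+\bar f},$$
with $h=f$ and $\beta=1$ where $\bar f=0$. Then $h$ lies between $(\sqrt f-\sqrt{\bar f})^2$ and twice that quantity, and
$$f\le2\bar f+2h,\quad \bar f\le2f+2h,\quad h\le f+\bar f,\quad\beta^2f\le h,\quad|\mathsf Th|\le3\beta|Q| .$$
Where $f\ge2\bar f$ we have $h\ge f/6$ and $\beta\ge1/3$.

We use the following functions of $(t,x)$. The size of the perturbation is measured by
$$\mathsf e=\int h\,dz,\qquad\mathsf p=\int\langle z\rangle h\,dz,\qquad \eta=\mathsf e+\int_{f>4\mu}f\log\frac f\mu\,dz .$$
The collision rates are
$$\mathsf n=\int\nu f\,dz,\qquad\mathsf m=\mathsf p+\int\nu h\,dz,\qquad\ell=\iint|v_1-w_1|\,hh_*\,dz\,dz_* .$$
The dissipation, and its sum with $\ell$, are
$$\mathsf d=\int\mathsf B\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2dz\,dz_*d\omega,\qquad\mathsf r=\ell+\mathsf d .$$
Finally, let
$$E(t)=\int\eta\,dx,\qquad D(I)=\int_I\!\int\mathsf d\,dx\,dt,\qquad q(t)=\iint\beta|Q|\,dz\,dx,\qquad\rho_i=\int f_i\,dv .$$

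Write $|\phi|_1=\int\langle z\rangle|\phi|$ and $|\phi|_2^2=\int\langle z\rangle\phi^2$. Where $f>K\sqrt\mu$ with $K$ large, we have $\log(f/\mu)\ge c\langle z\rangle\sqrt{\log K}$. Together with the bounds on $h$, this gives
$$\int_{f>K\sqrt\mu}\langle z\rangle f\,dz\le\frac{C\eta}{\sqrt{\log K}},\qquad\mathsf p\le C(1+\eta),\qquad|f-\bar f|_1\le C(\sqrt{\mathsf e}+\mathsf p).\tag{3.1}$$

### 3.1 Entropy

Since $(X-Y)\log(X/Y)\ge4(\sqrt X-\sqrt Y)^2$, the H-theorem gives
$$H(t)+D([s,t])\le H(s).\tag{3.2}$$
As usual, vacuum is handled by testing with $\log(f/\mu+\varepsilon)$ and using Fatou's lemma. Lemma 2.2 justifies the integration in $x$.

On the circle, $f\log(f/\mu)\ge-\mu$ and conservation of mass give
$$E(t)+D([0,t])\le C.\tag{3.3}$$

On the line, let $\pi_t(x)=\frac12(1+t)^{-1/2}(1+|x|/\sqrt{1+t})^{-2}$, a probability density bounded by $1$. With $Z=f_A/(\pi_t\mu_A)$,
$$f_A\log_+(f_A/\mu_A)\le f_A\log Z+\pi_t\mu_A,\qquad|v|f_A\le f_A\log Z+\pi_t\mu_Ae^{|v|}.$$
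The part of $\eta$ due to $B$ is at most a constant times the relative entropy density of $B$. Therefore
$$c\Big(E(t)+\iint|v|f_A\Big)\le H(t)+\frac N2\log(1+t)+2\int\rho_A\log\Big(1+\frac{|x|}{\sqrt{1+t}}\Big)dx+C.\tag{3.4}$$
By Jensen's inequality, $X=\int|x|\rho_A\,dx$ satisfies $X'\le C\log(2+t+X)$. Hence, on the line,
$$\int|x|\rho_A\,dx\le C(1+t)^2,\qquad E(t)+D([0,t])\le C\log(2+t).\tag{3.5}$$

### 3.2 Pointwise consequences of dissipation

We have $ff_*\le2f'f_*'+2(\sqrt{f'f_*'}-\sqrt{ff_*})^2$. By reversing the collision, the integral of $\mathsf Bf'f_*'$ over $\{|v_1-w_1|\le\frac14|v-w|\}$ equals $\mathsf n/4$. Thus $\mathsf n\le\frac12\mathsf n+2\mathsf d+C\iint|v_1-w_1|ff_*$. It follows that
$$\mathsf n\le C\Big(1+\int\langle v_1\rangle h\,dz+\mathsf r\Big),\qquad\mathsf m\le C(\mathsf p+\mathsf r).\tag{3.6}$$
For the second bound, note that $\int\nu h\le C\mathsf p$ if $\mathsf e\le1$, and $\int\nu h\le\mathsf n+\int\nu\bar f\le\mathsf n+C\mathsf p$ if $\mathsf e\ge1$.

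**Lemma 3.1.** *On the line there is $\delta>0$ with the following properties.*

*(a) If $\mathsf e\le\delta$, then*
$$\sqrt{f_A}=\alpha\sqrt{M_A}+u_A,\qquad\sqrt{f_B}=\sqrt{M_B}+u_B,\qquad|u|_2^2\le C\mathsf d,\qquad\rho_A=\alpha^2+\|u_A\|_{L^2}^2 .$$
*Here $M_A,M_B$ are Maxwellians with a common velocity and temperature, $M_A$ has density one, and their parameters are within $C\sqrt{\mathsf e}$ of those of $\mu_A,\mu_B$. Moreover $\mathsf p\le C(\mathsf e+\mathsf d)$ and $\mathsf e^2\le C\mathsf r$.*

*(b) Call $(t,x)$ **regular** if $\mathsf e\le\delta$ and $\mathsf d\le1$. At all other points,*
$$1+\mathsf n+\int\langle v_1\rangle h\,dz\le C\mathsf r .$$

*Proof.* (a) Let $M_B$ minimize $\|\sqrt{f_B}-\sqrt M\|_{L^2}$ among Maxwellians whose parameters lie in a small closed ball around those of $\mu_B$. The minimizer is within $C\sqrt{\mathsf e}$ of the centre, so it is interior. Hence $u_B\perp\{1,v,|v|^2\}\sqrt{M_B}$. Choose $\alpha\ge0$ so that $u_A\perp\sqrt{M_A}$. Then $\|u\|_{L^2}^2\le\mathsf e$.

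For a given pair of species, write $[\Phi]^2=\int|v-w|\,(\Phi(v',w')-\Phi(v,w))^2$. Then
$$[\phi\otimes\chi]\le C\big(\|\phi\|_{L^2}|\chi|_2+|\phi|_2\|\chi\|_{L^2}\big).$$
We use the classical coercivity of the linearized $BB$ operator [CIP, Ch. 7] and of the linear $AB$ operator [SY, §3]. Under the orthogonality conditions above, these state that
$$[u_B\otimes\sqrt{M_B}+\sqrt{M_B}\otimes u_B]\ge c|u_B|_2,\qquad[u_A\otimes\sqrt{M_B}]\ge c|u_A|_2 .$$
The constants are uniform by translation and scaling. Expanding $\sqrt{f_B}\otimes\sqrt{f_B}$ and $\sqrt{f_A}\otimes\sqrt{f_B}$ gives
$$|u_B|_2\le C\sqrt{\mathsf d}+C\sqrt\delta\,|u_B|_2,\qquad|u_A|_2\le C\sqrt{\mathsf d}+C\sqrt\delta\,(|u_A|_2+|u_B|_2).$$
So $|u|_2^2\le C\mathsf d$ for small $\delta$. Moreover
$$h\le C\mathsf e\exp(-c|v|^2)+4u^2.\tag{3.7}$$
This bounds $\mathsf p$. It also shows that every slab $\{|v_1-w_1|\le c'\}$ has $h$-mass at most $\mathsf e/2+C\mathsf d$, for a small fixed $c'$. Thus $\ell\ge c'\mathsf e(\mathsf e/2-C\mathsf d)$, and $\mathsf e^2\le C\mathsf r$.

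(b) If $\mathsf e\le\delta$ and $\mathsf d>1$, use (a) and (3.6). Now let $\mathsf e>\delta$, and let $a_0$ minimize $\int|v_1-a_0|h$. Then $\int|v_1-a_0|h\le\ell/\mathsf e$. By (3.6), it suffices to prove $\mathsf e\langle a_0\rangle\le C\mathsf r$. We may therefore assume $\ell\le\varepsilon^2\mathsf e\langle a_0\rangle$, where $\varepsilon\ll\delta$ is a small constant.

Let $S_\varepsilon=\{z:|v_1-a_0|\le\varepsilon\langle a_0\rangle\}$. Then $\int_{S_\varepsilon^c}h\le\varepsilon$, and $\int_{S_\varepsilon}\bar f\le C\varepsilon$ uniformly in $a_0$. Fix $c_1$ with $\int_{S_{2c_1}}\bar f\le\frac12$, and take $\varepsilon\ll c_1$. We obtain
$$\int_{S_\varepsilon}f\ge\frac{\mathsf e}2,\qquad\int_{S_{2c_1}^c}f\ge\frac18,\qquad\int_{S_\varepsilon^c}f\le4 .$$
Let $\mathcal C$ be the set of collisions with $z\in S_\varepsilon$, $z_*\notin S_{2c_1}$ and $z',z_*'\notin S_\varepsilon$. On $\mathcal C$ we have $|v-w|\ge c_1\langle a_0\rangle$. By (2.1), $\int_{\mathcal C}ff_*\ge\mathsf e/32$. By (2.1) for the reversed collision, $\int_{\mathcal C}f'f_*'\le C\varepsilon$. Hence
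$$\mathsf d\ge c\langle a_0\rangle\int_{\mathcal C}\big(\tfrac12ff_*-f'f_*'\big)\ge c\langle a_0\rangle\mathsf e .\qquad∎$$

### 3.3 The interaction potential

Let $\mathsf k=1_{(0,\infty)}$ on the line. On the circle let $\mathsf k$ be the periodic function equal to $1-x$ on $(0,1)$. Define
$$\mathcal I[g](x,z)=\iint\mathsf k\big(\operatorname{sgn}(v_1-w_1)(x_*-x)\big)\,g(x_*,z_*)\,dx_*dz_*,\qquad\mathcal F[g]=\int|v_1-w_1|\,g_*\,dz_* .$$
Put $\bar{\mathcal F}[g]=\int_{\mathbb T}\mathcal F[g]\,dx$ on the circle, and $\bar{\mathcal F}=0$ on the line. The derivative of $\mathsf k$ is the Dirac mass at $0$, minus $1$ on the circle. Hence
$$|\mathcal I[g]|\le\|g\|_{L^1},\qquad\mathsf T\,\mathcal I[g]=-\mathcal F[g]+\bar{\mathcal F}[g]+\mathcal I[\mathsf Tg].\tag{3.8}$$

**Lemma 3.2.** *Let $I$ be a compact time interval, $E_*\ge1+\sup_IE$ and $D=D(I)$. Then*
$$\int_I\!\int\mathsf m\le CE_*^2(1+|I|+D),\qquad\int_Iq\le CE_*\big(D+\sqrt{D(1+|I|)}\big).$$
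*On the line, moreover,*
$$\int_I\!\int\mathsf r\le CE_*^2\big(1+D+\sqrt{D|I|}\big).$$

*Proof.* Put $\mathcal N=\int_I\int\mathsf m$. With $\Delta=\sqrt{f'f_*'}-\sqrt{ff_*}$, we have $|f'f_*'-ff_*|\le\Delta^2+2|\Delta|\sqrt{ff_*}$. Since $\beta^2f\le h$,
$$\int_Iq\le D+2\sqrt{D\mathcal N}.$$
Differentiating $\iint h\,\mathcal I[h]$ and using (3.8) gives
$$\int_I\!\int\ell\le E_*^2+6E_*\int_Iq+\int_I\!\iint h\,\bar{\mathcal F}[h].$$
The last term vanishes on the line and is at most $CE_*^2|I|$ on the circle.

On the line, $\mathsf p\le C(\eta+\mathsf d)$ by (3.1) and Lemma 3.1(a). So in both settings $\int_I\int\mathsf p\le C(E_*|I|+D)$. Now (3.6) gives
$$\mathcal N\le CE_*^2(1+|I|)+CE_*\big(D+\sqrt{D\mathcal N}\big).$$
This bounds $\mathcal N$. The other two estimates follow by substitution. ∎

## 4. Uniform bounds

**Proposition 4.1.** *Let $f$ be a solution on $[0,T)$, $T\le\infty$, with data as in Theorem A or B. Suppose that*
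$$E(t)\le E_*,\qquad D(I)\le E_*(1+|I|)^{1/2}\tag{4.1}$$
*for all $t<T$ and all compact intervals $I\subset[0,T)$. Then $\|f(t)\|_k\le C_k$ for every $k$. Along characteristics, $\int_s^t\nu\ge c(t-s)-C$. The constants depend on $E_*$ but not on $T$.*

*Proof.* By Lemma 3.2,
$$\int_Iq\le C(1+|I|)^{3/4},\qquad\int_I\!\int\mathsf m\le C(1+|I|).\tag{4.2}$$

**Step 1: damping.** There are $c_0>0$ and a function $\Theta$ with $|\Theta|\le C$ such that
$$\mathsf T\Theta\le\nu-c_0\langle v_1\rangle+Cq(t).\tag{4.3}$$
Let $\sigma=\min\sigma_{ij}$, so that $\sigma\mathcal F[f]\le\nu$.

On the line take $\Theta=\sigma\mathcal I[h]$. Then (4.3) follows from (3.8), since $-h\le f-\bar f/2$ and $\mathcal F[\bar f]\ge c\langle v_1\rangle$.

On the circle take $\Theta=-\sigma\mathcal I[f]$. By (3.1), the total mass with $|w_1-v_1|\le\varepsilon\langle v_1\rangle$ is at most $CK\varepsilon+CE_*/\sqrt{\log K}$. For suitable $K$ and $\varepsilon$ this is less than half the conserved mass. So $\bar{\mathcal F}[f]\ge c\langle v_1\rangle$, and (4.3) follows.

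Integrating (4.3) and using (4.2) proves the assertion about $\nu$.

**Step 2: an $L^4$ collision inequality.** Fix $k\ge k_0$, and fix $K_0$ such that $\Lambda:=K_0\langle z\rangle^{-k-2}\ge2\mu$. For large $K$ put
$$F=\langle z\rangle^k(f-\Lambda)_+,\qquad f^\flat=\min(f,K\sqrt\mu),\qquad g=f-f^\flat .$$
We claim that there is $C_1=C_1(k)$, **independent of $K$**, such that for every $\varepsilon>0$ and at each $(t,x)$,
$$\int F^3\langle z\rangle^k(Q^+-\nu\Lambda)_+\,dz\le\int\Big(\frac\nu4+C_1\mathcal F[g]+3\varepsilon\Big)F^4dz+C_{k,K,\varepsilon}\,\mathsf m .\tag{4.4}$$
We use $Q^+\le\frac12G(g,g)+G(f,f^\flat)$, and may assume $\varepsilon\le1/12$.

*(i) The term $G(g,g)$.* Apply Ptolemy's inequality to the points $(1,0),(0,\hat v),(0,v),(0,w)$ of $\mathbb R^4$. It gives
$$\langle\hat v\rangle\,|v-w|\le\langle v\rangle\,|\hat v-w|+\langle w\rangle\,|\hat v-v| .$$
By symmetry between $z$ and $z_*$,
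$$\int F^3\langle z\rangle^kG(g,g)\le C_k\int P(z)F(\hat z)^3d\pi .$$
Here $P=\langle z\rangle^kg\le F+K_0\langle z\rangle^{-2}$, and $d\pi=\mathsf B\gamma^kg_*\,dz\,dz_*d\omega$ is summed over both choices of $\hat z$.

Put $Z=\int\nu F^4+\mathsf p$. By $g\le6h$ and (2.2),
$$\int\nu[g]P^4dz+\int P(z)^4d\pi+\int F(\hat z)^4d\pi\le C_kZ .$$
For $0<\vartheta<1$, let $\mathcal U=\{|\hat v_1-w_1|\le\vartheta|v-w|\}$. By (2.1), $\int_{\mathcal U}P^4d\pi\le C_k\vartheta Z$. On $\mathcal U^c$ we have $\vartheta|\hat v-w|\le\gamma_0|\hat v_1-w_1|$, so (2.2) gives
$$\int_{\mathcal U^c}F(\hat z)^4d\pi\le C_k\vartheta^{-1}\int\mathcal F[g]F^4 .$$
By Hölder's inequality on $\mathcal U$ and on $\mathcal U^c$, the term is at most
$$C_k\vartheta^{1/4}Z+C_kZ^{1/4}\Big(\vartheta^{-1}\int\mathcal F[g]F^4\Big)^{3/4}\le\frac Z{12}+C_1\int\mathcal F[g]F^4,$$
once $\vartheta=\vartheta(k)$ is small.

*(ii) The term $G(f,f^\flat)$ for $\langle z\rangle>R$.* Take $R_k$ large enough for both exponents $k$ and $k+2$, and use $f\le\Lambda+\langle z\rangle^{-k}F$. By Lemma 2.1(c), $G^<(\Lambda,f^\flat)\le\nu\Lambda$, and $G^<(\langle\cdot\rangle^{-k}F,f^\flat)$ contributes at most $\frac1{12}\int\nu F^4$.

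By Lemma 2.1(a),
$$\langle z\rangle^k(G-G^<)(f,f^\flat)\le C_{k,K}(1+\|F\|_{L^4})\exp(-c_k\langle z\rangle^2).$$
This contributes at most $C(1+\|F\|_{L^4})\|F\|_{L^4}^3\,\varsigma$, where
$$\varsigma^4=\int_{F>0,\ \langle z\rangle>R}\exp(-4c_k\langle z\rangle^2)\,dz .$$
We have $\varsigma\to0$ uniformly as $R\to\infty$. Also $\varsigma^4\le C\mathsf e$, because $h\ge\Lambda/6$ where $F>0$. For large $R$ the contribution is at most $\varepsilon\int F^4+C\mathsf e$.

*(iii) The term $G(f,f^\flat)$ for $\langle z\rangle\le R$.* By Lemma 2.1(b), for $0<r<1$,
$$\langle z\rangle^kG(f,f^\flat)\le C\int_{|v-w|<r}\frac{F_*}{|v-w|}\,dz_*+C_r(1+\nu).$$
By Young's convolution inequality, the first term contributes at most $Cr^2\int F^4\le\varepsilon\int F^4$ for small $r$. For the second, $C_rF^3\le\varepsilon F^4+C1_{F>0}\le\varepsilon F^4+Ch$ on $\{\langle z\rangle\le R\}$. This proves (4.4).

**Step 3: a Lyapunov functional.** Let
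$$W=2+12C_1\mathcal I[g]+\varepsilon_1\Theta,\qquad Y(t)=\iint WF^4\,dz\,dx .$$
Choose $0<\varepsilon_1\le1$ with $\varepsilon_1|\Theta|\le\frac12$. By (3.1), we can then choose $K$ so large that
$$12C_1\mathcal I[g]\le\tfrac12,\qquad12C_1\bar{\mathcal F}[g]\le\tfrac14\varepsilon_1c_0\langle v_1\rangle .$$
Thus $1\le W\le3$. Since $|\mathsf Tg|\le3\beta|Q|$, (3.8) and (4.3) give
$$\mathsf TW\le-12C_1\mathcal F[g]+\nu-\tfrac34\varepsilon_1c_0+Cq .$$
Also $\mathsf TF^4=4F^3\langle z\rangle^k(Q^+-\nu\Lambda)-4\nu F^4$. So (4.4) gives
$$\int W\,\mathsf TF^4\,dz\le\int\big(12C_1\mathcal F[g]-\nu+36\varepsilon\big)F^4dz+C\mathsf m .$$
The terms containing $\mathcal F[g]$ and $\nu$ cancel. For small $\varepsilon$ we obtain
$$Y'\le(-c+Cq)\,Y+C\int\mathsf m\,dx .$$
By (4.2) and Gronwall's lemma, $Y$ is bounded.

**Step 4: from $L^4$ to $L^\infty$.** For $\tau>0$, $r\ge1$ and any function $P$ of $x$,
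$$\Big(\int|P(x-\tau v_1)|^r\langle z\rangle^{-4}dz\Big)^{1/r}\le C(1+\tau^{-1/r})\|P\|_{L^r_x}.\tag{4.5}$$
To see this, integrate first in $v_2,v_3$ and then change variables, summing over periods on the circle.

Let $P(t,x)=\|F\|_{L^4_z}^2$, with $F$ formed using the exponent $k+2$. By Step 3, $P$ is bounded in $L^2_x$. By Lemma 2.1(a), $\langle z\rangle^kQ^+\le C(1+P)$. Step 1 and Duhamel's formula give
$$\langle z\rangle^kf(t,x,z)\le C+C\int_0^te^{-c\tau}P(t-\tau,x-\tau v_1)\,d\tau .$$
By (4.5) with $r=2$, $\langle z\rangle^{k-2}f$ is bounded in $L^2_z$, uniformly in $(t,x)$. Since $k$ is arbitrary, Lemma 2.1(a) bounds every $\|Q^+\|_k$. A second use of Duhamel's formula bounds every $\|f\|_k$. ∎

By (3.3) and (3.5), condition (4.1) holds on every bounded interval of existence. With Lemma 2.2, this proves **global existence and uniqueness in both theorems**.

**Lemma 4.2.** *Suppose (4.1) holds with $T=\infty$. Let $f_\infty=\mathcal M$ on the circle and $f_\infty=\bar f$ on the line. If $f(t)\to f_\infty$ in $L^4_{x,z}$, then $\|f(t)-f_\infty\|_k\to0$ for all $k$.*

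*Proof.* Let $\phi=f-f_\infty$ and $P=\|\langle z\rangle^3\phi\|_{L^2_z}$. By the uniform bounds,
$$P^2\le C\int|\phi|\langle z\rangle^{-4}dz .\tag{4.6}$$
So $P(t)\to0$ in $L^8_x$. We have $\mathsf T\phi+\nu\phi=\frac12G(\phi,f+f_\infty)-\nu[\phi]f_\infty$, and hence
$$|\mathsf T\phi+\nu\phi|\le CP.\tag{4.7}$$
Duhamel's formula, the damping, (4.5) with $r=8$ and (4.6) show that $\sup_xP\to0$. Then (4.7) gives $\|\phi\|_0\to0$. Finally, $\|\phi\|_k^2\le\|\phi\|_0\|\phi\|_{2k}$. ∎

## 5. Proof of Theorem A

By (3.3), Proposition 4.1 applies with $T=\infty$. Since $D([0,\infty))<\infty$, Lemma 3.2 gives $\int_s^{s+L}\|Q\|_{L^1}\,dt\to0$ as $s\to\infty$, for each $L$. Thus on $[s,s+L]$, $f$ is close in $L^1$ to the solution $\tilde f$ of $\mathsf T\tilde f=0$ with $\tilde f(s)=f(s)$.

Write $f^{av}=\int_{\mathbb T}f\,dx$. For $\zeta(z)$ continuous with compact support, Fourier series in $x$ and Plancherel's theorem in $t$ give
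$$\int_{\mathbb R}\Big\|\int(\tilde f-\tilde f^{av})\zeta\,dz\Big\|_{L^2_x}^2dt\le C_\zeta\|f(s)\|_{L^2}^2 .$$
Average over $[s,s+L]$, and let $s\to\infty$ and then $L\to\infty$. We find times $t_n\to\infty$ at which $\mathsf d\to0$ and $\int(f-f^{av})\zeta\,dz\to0$ in $L^1_x$, for a countable dense family of $\zeta$.

Along a subsequence, $f^{av}(t_n)\rightharpoonup\phi$ in $L^2_z$. For almost every $x$, we may also assume that $f(t_n,x)\rightharpoonup\phi$ and $\mathsf d(t_n,x)\to0$. Tensor products converge weakly, and
$$\int\mathsf B\,|f'f_*'-ff_*|\le2\sqrt{\mathsf{dn}}\to0 .$$
So $\phi'\phi_*'=\phi\phi_*$, and $\phi$ is a Maxwellian equilibrium. By the conservation laws and the uniform bounds, $\phi=\mathcal M$.

This convergence is strong. Indeed, the self-collision terms satisfy $Q_{ii}^+-\nu_{ii}f_i\to0$ in $L^1_v$, and $\nu_{ii}$ converges locally uniformly to a positive function. The single-species hard-sphere gain operator maps bounded sets of $L^2(\langle v\rangle^kdv)$, $k$ large, to bounded sets of $H^1$ [Li, BoD]. So $Q_{ii}^+$ is locally precompact, and $f(t_n,x)\to\mathcal M$ in $L^1_z$.

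By dominated convergence, $\iint f\log(f/\mathcal M)\to0$ along $t_n$. This quantity is nonincreasing. The Csiszár–Kullback inequality therefore gives $f(t)\to\mathcal M$ in $L^1$ as $t\to\infty$, and hence in $L^4$. By Lemma 4.2, $\|f(t)-\mathcal M\|_k\to0$ for all $k$.

We now use the perturbative theorem of Briant and Daus [BrD, Theorem 2.2], or [GMM] for one species. It states the following for large $k$. Suppose nonnegative data on $\mathbb T^3$ are sufficiently close to $\mathcal M$ in $L^1_vL^\infty_x(\langle v\rangle^k)$ and have the same conserved quantities. Then the solution, which is unique near $\mathcal M$, converges exponentially in that norm, at a rate independent of the data.

Apply this from a large time onwards. By (4.6), $\sup_xP$ decays exponentially. For large $t$ we have $\nu\ge\frac12\inf\nu[\mathcal M]$, so (4.7) gives exponential decay of $\|f-\mathcal M\|_0$. Interpolation with the uniform bounds gives the decay of every $\|f-\mathcal M\|_k$ at half that rate. ∎

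## 6. Fick's law

From now on we work on the line. This section uses (3.5) but no uniform pointwise bound.

### 6.1 The corrector and the constitutive relations

Write $\mathcal L=\nu_0(\mathbb E-1)$. Here $\nu_0(v)=\sigma_{AB}\int|v-w|\mu_B\,dw$, and $\mathbb E$ averages over the outgoing velocity $v'$.

With probability at least $1/2$ we have $v\cdot w\le0$, and then $|v'|\le2|v-w|$. By (2.1), applied in a direction orthogonal to $v$, it follows that $\sup_v\mathbb E|\cos\angle(v,v')|<1$. So the equation
$$\Psi(v)=|v|/\nu_0(v)+\mathbb E\big[\cos\angle(v,v')\,\Psi(v')\big]$$
has a bounded radial solution. By rotation invariance, $\psi=\Psi\,v_1/|v|$ is a **bounded** solution of $-\mathcal L\psi=v_1$. By reversibility,
$$\kappa=\tfrac12\int\mathsf B\,\mu_A\mu_{B*}(\psi'-\psi)^2>0 .$$

Extend $\psi$ by zero to species $B$, and define
$$J=\iint(v_1-w_1)f_Af_{B*},\qquad\tilde J=-\int\psi\,Q\,dz,$$
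$$\Pi=\iint(v_1-w_1)\psi f_Af_{B*},\qquad\Pi_0=\int v_1\psi f_A,\qquad\mathcal K=\tfrac14\int\mathsf Bff_*(\psi'+\psi_*'-\psi-\psi_*)^2 .$$

**Lemma 6.1.** *With $\mathsf s=\sqrt{\rho_A\mathsf r}+\mathsf r$,*
$$|J-\tilde J|\le C\sqrt{\mathsf{dr}},\qquad\tilde J^2\le\mathsf d\,\mathcal K,\tag{6.1}$$
$$|\Pi-\kappa\rho_A|+|\Pi_0-\kappa\rho_A|+|\mathcal K-\kappa\rho_A|+\|f_A-\rho_A\mu_A\|_{L^1_v}\le C\mathsf s .\tag{6.2}$$

*Proof.* We have $\tilde J=\frac14\int\mathsf B(f'f_*'-ff_*)(\psi'+\psi_*'-\psi-\psi_*)$. Factor the difference of squares and use Cauchy–Schwarz and reversibility. This gives $\tilde J^2\le\mathsf d\mathcal K$.

Since $\int(v_1'-w_1')\,d\omega=0$, we have $J=\int(v_1-w_1)(f_Af_{B*}-f_A'f_{B*}')$. So $|J|+|\tilde J|\le C\sqrt{\mathsf{dn}}$. At points that are not regular, all the claims now follow from Lemma 3.1(b).

At a regular point, Lemma 3.1(a) gives $\alpha^2\le\rho_A\le\mathsf e\le C\sqrt{\mathsf r}$ and
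$$|f_A-\alpha^2M_A|_1\le C(\alpha\sqrt{\mathsf d}+\mathsf d),\quad|f_B-M_B|_1\le C\sqrt{\mathsf d},\quad|f_B-\mu_B|_1\le C(\sqrt{\mathsf e}+\sqrt{\mathsf d}).\tag{6.3}$$
In particular, the rate of $AA$ collisions is at most $C\rho_A|f_A|_1\le C\mathsf r$. These collisions contribute $O(\mathsf r)$ to $\mathcal K$ and $O(\sqrt{\mathsf{dr}})$ to $\tilde J$.

Next, (6.3) gives $|f_A-\rho_A\mu_A|_1+\rho_A|f_B-\mu_B|_1\le C\mathsf s$. For the pair $(\rho_A\mu_A,\mu_B)$, each of $\Pi$, $\Pi_0$ and the cross-species part of $\mathcal K$ equals $\kappa\rho_A$. This proves (6.2).

The cross-species part of $J-\tilde J$ is $\mathcal B(f_A,f_B)$, where
$$\mathcal B(\phi,\chi)=\iint(v_1-w_1)\phi\chi_*+\int\mathsf B\,\phi\chi_*(\psi'-\psi),\qquad|\mathcal B(\phi,\chi)|\le C|\phi|_1|\chi|_1 .$$
There are two cancellations. First, $\mathcal B(\cdot,\mu_B)=0$ by the choice of $\psi$. Second, $\mathcal B(M_A,M_B)=0$ because the two Maxwellians have a common velocity and temperature. Hence
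$$\mathcal B(f_A,f_B)=\alpha^2\mathcal B(M_A,f_B-M_B)+\mathcal B(f_A-\alpha^2M_A,f_B-\mu_B)=O(\mathsf e\sqrt{\mathsf d}+\mathsf d).$$
This is $O(\sqrt{\mathsf{dr}})$. ∎

Let $T$ be large, and write $X\lesssim Y$ for $X\le C(\log T)^CY$. Let $I\subset[0,T]$ be an interval with $|I|\le\tau$, where $\tau\ge1$. By (3.5), Lemma 3.2 and Cauchy–Schwarz,
$$\int_Iq+\int_I\!\int\mathsf r\lesssim\tau^{1/2},\qquad\int_I\!\int\sqrt{\mathsf{dr}}\lesssim\tau^{1/4},\qquad\int_I\!\int\mathsf s\lesssim\tau^{3/4},\qquad\int_I\!\int\mathsf p\lesssim\tau .\tag{6.4}$$

### 6.2 Displacement of the background

The mass coordinate of gas $B$ is
$$y(t,x)=x+\int_{-\infty}^x(\rho_B-1).$$
It is Lipschitz locally in time, and $\mathsf Ty=\int(v_1-w_1)f_{B*}\,dw$.

**Lemma 6.2.** *We have $\sup_x|y(T,x)-x|\lesssim T^{1/3}$.*

*Proof.* Let $R=\log T$, and truncate the collision invariants as follows:
$$\varphi=\big(1_{i=B},\ m_iv_11_{m_i|v|^2\le R^2},\ m_i|v|^21_{m_i|v|^2\le R^2}\big),\qquad U=\int\varphi\,(f-\bar f)\,dz .$$
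Let $\mathbb A$ be the matrix of the Euler equations of gas $B$, linearized at $\mu_B$, in the corresponding untruncated variables. Its eigenvalues $0,\pm\sqrt{5/(3m_B)}$ are distinct. Then
$$\partial_tU+\mathbb A\,\partial_xU=-\partial_x\mathcal R+\mathcal S,\qquad\mathcal R=\int v_1\varphi(f-\bar f)\,dz-\mathbb AU,\qquad\mathcal S=\int\varphi\,Q\,dz .$$
We claim that
$$|\mathcal R|\le CR^2\big(\mathsf p+\sqrt{\mathsf d}+e^{-cR^2}\big),\qquad|\mathcal S|\le CR^2\sqrt{\mathsf d\,(\mathsf r+e^{-cR^2})}.\tag{6.5}$$

At a regular point, (6.3) shows that $f-\bar f$ is a linearized Maxwellian of gas $B$, up to an error $O(\mathsf e+\sqrt{\mathsf d})$ in $|\cdot|_1$. The linearized Maxwellian contributes only a truncation error to $\mathcal R$. At other points, $|f-\bar f|_1\le C(\mathsf p+\sqrt{\mathsf d})$ by (3.1). This proves the first bound.

Only collisions with $m_i|v|^2+m_j|w|^2>R^2$ contribute to $\mathcal S$. By Lemma 3.1, their rate is at most $C(\mathsf r+e^{-cR^2})$. Cauchy–Schwarz gives the second bound.

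Fix $x_0$. Let $\chi$ be smooth and monotone, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put
$$\chi_L=\chi((x-x_0)/L),\qquad L=T^{2/3},\qquad\zeta=\chi_L-\chi_{T^2}.$$
Diagonalize $\mathbb A$, and test the component of speed $c_j$ with $\zeta(x+c_j(T-t))$. Since $e^{-cR^2}$ is smaller than every power of $1/T$, (6.4) and (6.5) give
$$\Big|\int\zeta\,(\rho_B(T)-1)\Big|\lesssim1+T/L+\sqrt{T/L}+T^{1/4}\lesssim T^{1/3}.$$
By (3.1),
$$\int|1_{x<x_0}-\chi_L|\,|\rho_B(T)-1|\lesssim\sqrt L=T^{1/3},$$
where we used $|\rho_B-1|\le C(\sqrt{\mathsf e}+\mathsf e)$. Finally, conservation of mass and (3.1) give
$$\Big|\int\chi_{T^2}(\rho_B(T)-1)\Big|\le C+\frac C{T^2}\int_0^T\!\!\int_{|x-x_0|\le T^2}(\sqrt{\mathsf e}+\mathsf p)\lesssim1 .$$
Adding the three bounds proves the lemma. ∎

### 6.3 Proof of Theorem B(2)

Put
$$\varepsilon=T^{-1/36},\qquad L_0=\varepsilon^{-2},\qquad L_1=\varepsilon^{-3},\qquad\tau=\varepsilon^{-8}=T^{2/9}.$$
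Let $t_0\in[T-\tau,T]$, and write $y=y(t_0,\cdot)$ when no time is indicated.

**Step 1: diffusion in the mass coordinate.** Suppose $|\partial^n\varphi_0|\le CL_0^{-n}$ for $0\le n\le3$. Let $\varphi(t)=\Gamma_{t_0-t}*\varphi_0$. Then $\varphi_t+\kappa\varphi_{yy}=0$ and $|\partial_y^n\varphi|\le C(L_0^2+t_0-t)^{-n/2}$. Evaluating $\varphi$ at $(t,y(t,x))$, we get
$$\frac d{dt}\iint f_A(\varphi+\psi\varphi_y)=\int\Big(\varphi_y(J-\tilde J)+\varphi_{yy}(\Pi-\kappa\rho_A)-\kappa\varphi_{yyy}\int\psi f_A\,dv\Big)dx .$$
By Lemma 6.1 and (6.4), the times with $L_0^2+t_0-t\in[\tau',2\tau']$ contribute $\lesssim\tau'^{-1/4}$. The dyadic sum over $\tau'\ge L_0^2$ is $\lesssim L_0^{-1/2}=\varepsilon$.

The boundary terms containing $\psi$ are $O(1/L_0)$. The remaining initial term is $N\varphi(0,0)+O(T^{-1/2})$. Therefore
$$\Big|\int\rho_A(t_0)\,\varphi_0(y)\,dx-N\int\Gamma_{t_0}\varphi_0\Big|\lesssim\varepsilon.\tag{6.6}$$

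**Step 2: return to $x$.** Suppose $|\zeta|\le1$ and $|\zeta'|\le C/L_1$. The map $y$ is nondecreasing and onto. The set $\{\rho_B<\frac12\}$ has measure at most $CE(t_0)$, so
$$|x_1-x_2|\le2|y(x_1)-y(x_2)|+CE(t_0).$$
Compose $\zeta$ with a monotone right inverse of $y$, and mollify at scale $L_0$. This gives a function $\varphi_0$ as in Step 1, with $|\varphi_0(y(x))-\zeta(x)|\lesssim L_0/L_1=\varepsilon$.

Moreover $\int\Gamma_{t_0}\varphi_0=\int\Gamma_{t_0}(y)\varphi_0(y)\rho_B\,dx$. By Lemma 6.2 and $|\rho_B-1|\le C(\sqrt{\mathsf e}+\mathsf e)$,
$$\|\Gamma_{t_0}(y)\rho_B-\Gamma_{t_0}\|_{L^1_x}\lesssim T^{-1/6}+T^{-1/4}.$$
So (6.6) yields
$$\Big|\int(\rho_A(t_0)-N\Gamma_{t_0})\,\zeta\,dx\Big|\lesssim\varepsilon.\tag{6.7}$$

**Step 3: strong convergence at one time.** Let $t_1=t_0+L_1$. Averaging over $t_0\in[T-\tau,T-L_1]$ and using (6.4), we can choose $t_0$ so that
$$\int\mathsf s(t_0)\,dx+\int\mathsf s(t_1)\,dx+\int_{t_0}^{t_1}q\lesssim\tau^{-1/4}+L_1\tau^{-1/2}\lesssim\varepsilon .$$
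Write $\approx$ for equality up to an $L^1$ error $\lesssim\varepsilon$. Since $\|\mathsf Tf_A\|_{L^1}\le q$, (6.2) gives
$$\rho_A(t_1,x)\mu_A\approx f_A(t_1)\approx\rho_A(t_0,x-L_1v_1)\mu_A .$$
Integrating in $v$ gives $\rho_A(t_1)\approx\rho_A(t_0)*\mathcal G$, where $\mathcal G$ is the centred Gaussian of variance $L_1^2/m_A$.

Apply (6.7) to $\zeta=\zeta_0*\mathcal G$ for arbitrary $|\zeta_0|\le1$. This gives $\rho_A(t_0)*\mathcal G\approx N\Gamma_{t_0}*\mathcal G\approx N\Gamma_T$. Thus $f_A(t_1)\approx\Phi:=N\Gamma_T\mu_A$.

**Step 4: from $t_1$ to $T$.** The function $f_A$ solves the linear equation
$$\mathsf T\phi=\mathcal A\phi:=\iint\mathsf B(\phi'f_*'-\phi f_*)\,dz_*d\omega ,$$
and $\int\operatorname{sgn}(\phi)\,\mathcal A\phi\,dv\le0$. With $\bar f$ in place of $f$, this operator annihilates $\mu_A$. Hence, by (3.1),
$$\frac d{dt}\|f_A-\Phi\|_{L^1}\le\|\mathcal A\Phi-v_1\partial_x\Phi\|_{L^1}\le C\int\Gamma_T(\sqrt{\mathsf e}+\mathsf p)\,dx+CT^{-1/2}.$$
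The integral of the right side over $[t_1,T]$ is $\lesssim\tau T^{-1/4}=\varepsilon$. So $\|f_A(T)-N\Gamma_T\mu_A\|_{L^1}\lesssim T^{-1/36}$, which proves (2). ∎

## 7. Proof of Theorem B(1) and B(3)

We first show that, for large $s$ and all $t\ge s$,
$$D([s,t])\ge\frac N2\log\frac ts-Cs^{-1/50}.\tag{7.1}$$

Let $\xi(t,x)=x/(2\kappa t)$ for $|x|\le\sqrt t\log t$, extended continuously by constants in $x$. Then
$$\xi^2+|\xi_x|\le Ct^{-1}\log^2t,\qquad|\xi_t|\le Ct^{-3/2}\log t .$$
By (6.1), $\mathsf d\ge2\xi\tilde J-\xi^2\mathcal K$. The equation gives $\tilde J=-\partial_t\int\psi f_A\,dv-\partial_x\Pi_0$. Integrating by parts,
$$D([s,t])\ge\int_s^t\!\!\int(2\xi_x\Pi_0-\xi^2\mathcal K)-Cs^{-1/2}\log s .$$

We now make three replacements:

- Replace $\Pi_0$ and $\mathcal K$ by $\kappa\rho_A$. By (6.2), and (6.4) on dyadic intervals, this costs $O(s^{-1/5})$.
- Replace $\rho_A$ by $N\Gamma$. By Theorem B(2), this costs $O(s^{-1/50})$.
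- Remove the cutoff in $\xi$. The Gaussian tail makes this cost $O(s^{-1})$.

For $\xi=x/(2\kappa t)$ we have $\kappa\int\Gamma_t(2\xi_x-\xi^2)\,dx=1/(2t)$. This proves (7.1).

Put $\tilde H(t)=H(t)+\frac N2\log t$. By (3.2) and (7.1),
$$\tilde H(t)\le\tilde H(s)+Cs^{-1/50}\qquad(t\ge s).\tag{7.2}$$

Next, the integral on the right of (3.4) is bounded. Its part over $|x|\le t^4$ is $O(1+t^{-1/40}\log t)$ by Theorem B(2). Its part over $|x|>t^4$ is at most $Ct^{-2}\int|x|\rho_A\le C$ by (3.5). Thus
$$cE(t)\le\tilde H(t)+C .$$
Together with (7.2), this shows that $\tilde H$ converges, which is (3). It also shows that **$E$ is bounded**.

Now (3.2) reads
$$D([s,t])\le\frac N2\log\frac ts+\tilde H(s)-\tilde H(t).$$
So $D(I)\le C\log(2+|I|)$ for all $I$, and $D([t-L,t])\to0$ as $t\to\infty$ for each fixed $L$. In particular (4.1) holds with $T=\infty$, and every $\|f(t)\|_k$ is bounded.

Let $V(t)=\iint(f-\bar f)^4$. Since $f$ is bounded, we have $\int(f-\bar f)^4dz\le C\mathsf r$. At regular points this follows from (3.7) and $\mathsf e^2\le C\mathsf r$, and elsewhere from $\mathsf r\ge c$. Also $V'\le Cq$, because $|f-\bar f|\le C\beta$. Therefore
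$$V(t)\le\frac CL\int_{t-L}^t\!\int\mathsf r+C\int_{t-L}^tq .$$
By Lemma 3.2, $\limsup_{t\to\infty}V(t)\le C/L$. Since $L$ is arbitrary, $V(t)\to0$. Lemma 4.2 now gives (1), and Theorem B is proved. ∎
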